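\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\a}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\bP}{\mathbf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\BH}{\mathbb H}
\newcommand{\BX}{\mathbb X}
\newcommand{\fe}{\mathfrak e}
\newcommand{\tc}{\tilde c}
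\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{{\rm tr}}

\begin{document}
\title[Instability of kinetic Poiseuille flow]{Tollmien--Schlichting instability of plane Poiseuille flow for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Plane Poiseuille flow is known to be unstable at high Reynolds number when it is described by the Navier--Stokes equations. We prove that it is also unstable when it is described by the Boltzmann equation. We consider hard spheres driven by a constant force between two diffusely reflecting plates, construct the steady flow, and show that it is spectrally and nonlinearly unstable above a threshold Reynolds number. The threshold is uniform for forces in any bounded range. No further relation between the Mach and Knudsen numbers is imposed, and the flow need not be subsonic. The proof is a kinetic version of the quasi-compressible-Stokes iteration of Yang and Zhang.
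\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The laminar flow between two parallel plates is the classical example of a motion that is stable in an ideal fluid and is destabilized by a small viscosity. The growing disturbances, called Tollmien--Schlichting (T-S) waves, were found by Heisenberg and analyzed further by Lin, cf. \cite{DR,H,Lin}. For the incompressible Navier--Stokes equations their existence was proved by Grenier--Guo--Nguyen \cite{GGN}.

In a gas, viscosity and the no-slip condition are not part of the basic model. They result from collisions and from reflection at the walls, and the Reynolds number is essentially the ratio of the Mach number to the Knudsen number. It is therefore natural to ask whether Heisenberg's instability is present in the Boltzmann equation itself. The steady Poiseuille solution of that equation was constructed for small forces by Esposito--Lebowitz--Marra \cite{ELM1} in 1994, but to our knowledge its stability at high Reynolds number has remained open. The purpose of this paper is to show that it is unstable.

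\subsection{Problem and main result}
For $x\in\mathbb R$, $y\in(-1,1)$ and $v\in\mathbb R^3$, consider
\begin{equation}\label{BE}
\pa_tF+v_1\pa_xF+v_2\pa_yF+\ka g\,\pa_{v_1}F=\ka^{-1}Q(F,F).
\end{equation}
Here $\ka>0$ is the Knudsen number, $\ka g>0$ is a constant force, and
$$Q(F,G)=Q^+-Q^-=\iint_{\mathbb R^3\times\mathbb S^2}|(v-v_*)\cdot\omega|\,\big(F(v_*')G(v')-F(v_*)G(v)\big)\dd\omega\dd v_*$$
is the hard-sphere collision operator. We put $Q_s(F,G)=Q(F,G)+Q(G,F)$. Let $\Gamma_\pm=\{|y|=1,\ \pm yv_2>0\}$ be the outgoing and incoming boundaries. The walls are at rest, have unit temperature and reflect diffusely:
\begin{equation}\label{BC}
F=\CD F:=j[F]\,M_w\ \text{ on }\Gamma_-,\qquad j[F]=\int_{yv_2>0}|v_2|F\dd v,\qquad M_w=\frac{e^{-|v|^2/2}}{2\pi}.
\end{equation}

The hydrodynamic Poiseuille flow is the even solution $(\rho,U,T)(y)$ of
\begin{equation}\label{NS}
\left\{\begin{aligned}
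&\rho T=P=\text{const},\qquad (\mu U')'=-g\rho,\qquad (kT')'=-\mu U'^2,\\
&U(\pm1)=0,\qquad T(\pm1)=1,\qquad \textstyle\int_{-1}^1\rho\dd y=2,
\end{aligned}\right.
\end{equation}
where $\mu=\mu_0\sqrt T$ and $k=k_0\sqrt T$ are the transport coefficients defined in \eqref{muk}. By Lemma \ref{lemA} it exists and is unique for every $g$. We fix an arbitrary $g_1>0$ and let $0<g\le g_1$. In this range the Mach number is comparable to $g$, and we define the Reynolds number by
$$R=g/\ka .$$
Set
$$\xi=(v_1-U,v_2,v_3),\qquad M=\frac{\rho\,e^{-|\xi|^2/2T}}{(2\pi T)^{3/2}},\qquad M_*=e^{-|v|^2/2T_*},\qquad W=M+\ka^2M_*,$$
where $T_*$ is a constant larger than the maximum of $T$ over all $y$ and all $g\le g_1$. We use the norms
$$\|f\|^2=\iint\frac{|f|^2}{W}\dd v\dd y,\qquad \|f\|_\infty=\sup_{y,v}\frac{\jv^3|f|}{\sqrt W},\qquad \jv=(1+|v|^2)^{1/2}.$$
Our main result is the following.

\begin{theorem}\label{main}
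Let $g_1>0$. There are $C,K_0>1$ such that for every $K\ge K_0$ there is $R_0$ with the following property. If $0<g\le g_1$, $R\ge R_0$ and $\a=KR^{-1/7}$, then:
\begin{enumerate}
\item Problem \eqref{BE}--\eqref{BC} has a steady solution $F_s(y,v)\ge0$ with $\iint F_s=2$ and $\|F_s-M\|_\infty\le C\ka$.
\item The linearization of \eqref{BE}--\eqref{BC} at $F_s$ has a non-trivial solution $e^{i\a x+\lambda t}f(y,v)$ with $\|f\|_\infty<\infty$ and
$$C^{-1}gK^{-1/2}R^{-3/7}\le\re\lambda\le C\,gK^{-1/2}R^{-3/7}.$$
It can be normalized so that $\|f-g^{-1}\pa_yM\|\le C_KR^{-1/7}$.
\item Problem \eqref{BE}--\eqref{BC} has a solution $F\ge0$ on $-\infty<t\le0$, of period $2\pi/\a$ in $x$ and with the same mass as $F_s$, such that
$$F(0)\ne F_s,\qquad \sup_x\|F(t)-F_s\|_\infty\le\ka\,e^{t\re\lambda}\quad(t\le0).$$
In particular, $F_s$ is unstable in the sense of Lyapunov.
\end{enumerate}
\end{theorem}

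\begin{remark}
We comment on the scope of Theorem \ref{main}.
\begin{itemize}
\item[(a)] The only smallness assumption is $\ka/g\le R_0^{-1}$. The theorem thus covers the compressible regime ($g$ fixed, $\ka\to0$), the incompressible regime ($R\ge R_0$ fixed, $\ka\to0$), and every scaling between them.
\item[(b)] There is no subsonic condition. The flow is supersonic on the center line for large $g$ provided that the Prandtl number $5\mu_0/2k_0$ is at most $9/8$; see the Appendix. Its numerical value for hard spheres is about $0.66$.
\item[(c)] The growth rate is comparable to $g(\a R)^{-1/2}$, in agreement with \cite{GGN}. To leading order the mode is a transverse displacement of the whole stream.
\item[(d)] We do not compute the critical Reynolds number. The distance between $F(0)$ and $F_s$ in part (3) depends on $\ka$, and we do not claim that it is of order one.
\end{itemize}
\end{remark}

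\subsection{Relevant literature}
For incompressible flow, T-S waves in a channel were constructed in \cite{GGN} by a Rayleigh--Airy iteration for the Orr--Sommerfeld equation. We refer to Li--Wang--Zhang \cite{LWZ} for recent work on the neutral curves and traveling waves. A compressible flow has no Orr--Sommerfeld equation. T. Yang and Z. Zhang \cite{YZ} overcame this by the quasi-compressible-Stokes iteration, and proved the instability of isentropic boundary layers for Mach numbers below $1/\sqrt3$. Masmoudi--Wang--Wu--Zhang \cite{MWWZ} reached the whole subsonic range, and Li--Yang--Zhang \cite{LYZ} applied the iteration to steady problems. The closest macroscopic result to ours is that of A. Yang and Z. Zhang \cite{AYZ} on isentropic Poiseuille-type flow. A different instability of compressible Poiseuille flow was found by Kagei--Nishida \cite{KN}. None of these works allows heat conduction, which cannot be avoided in a kinetic problem at finite Mach number.

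For the Boltzmann equation, steady channel flows with small data were constructed in the hydrodynamic limit in \cite{ELM1,ELM2}. At fixed Knudsen number, steady states near equilibrium are known to be stable in several settings, cf. \cite{CZ,DLY,EGKM}. Taylor--Couette and Rayleigh--B\'enard bifurcations were studied in \cite{AEMN,AN} at small Mach number and bounded Reynolds or Rayleigh number. Kinetic versions of linear stability theory have been formulated in the physics literature, for the BGK model \cite{Zou} and for the full collision operator \cite{Th}. We know of no earlier proof of T-S instability for the Boltzmann equation. Part (1) of the theorem is due to \cite{ELM1} for small $g$, apart from the particular norm and the sign of $F_s$.

The central idea of our proof is that of \cite{YZ}. One alternates between a structured approximation, which can absorb the stretching term, and a dissipative one, obtained by deleting that term. We also take from \cite{YZ} the use of the continuity equation to gain a factor $\a$ in the normal velocity, and the conclusion by Rouch\'e's theorem. Here the two approximations belong to different levels of description: the first is a fluid system and the second is a kinetic equation.

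\subsection{Strategy of proof}
The argument has four steps.

\underline{Step 1. An energy inequality.} In $L^2(M^{-1})$ the transport operator produces a term that is cubic in $v$ and is not controlled by collisions. Caflisch \cite{C} treated this by splitting the unknown between a local and a global Maxwellian. We put both into the single weight $W$. Then $|\pa_y\log W|\lesssim|\log\ka|$, while the collision operator remains coercive up to $O(\ka^2)$. The only dangerous term left is the stretching term $\CB f$, which depends on $f$ only through its normal mass flux.

\underline{Step 2. The steady flow.} In the steady problem the normal mass flux vanishes, so $\CB$ is absent. Five moments of the remainder solve the linearization of \eqref{NS} up to small errors. This gives $F_s$ without constructing Knudsen layers.

\underline{Step 3. A relaxed eigenvalue problem.} We keep the boundary condition exact and allow a normal body force of fixed shape and unknown strength $\Delta$. Let $\de\approx R^{-2/7}$ be the thickness of the viscous sublayer.
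\begin{itemize}
\item \underline{Quasi-compressible approximation.} A source of stretching type is resolved by a simplified heat-conducting fluid system. Its solution is lifted to a function of $(y,v)$ by one Chapman--Enskog correction.
\item \underline{Stokes approximation.} The error of the lift, in the interior and on the walls, is removed by solving the linearized Boltzmann equation with $\CB$ deleted. This loses less on microscopic errors than on macroscopic ones.
\item \underline{Iteration.} Restoring $\CB$ creates a new source of stretching type, which is smaller than the original one by a factor $\de^{1/2}$.
\end{itemize}

\underline{Step 4. Removal of the force.} The strength $\Delta$ is holomorphic in the wave speed and is close to an explicit ratio of Airy functions. It therefore has a zero, which is the unstable eigenvalue. The nonlinear solution is then given by a convergent series, in the spirit of Grenier's expansion \cite{Gre}.

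Sections 2 and 3 contain Steps 1 and 2. The approximate dispersion relation is studied in Section 4, and the relaxed problem is solved in Section 5. Theorem \ref{main} is proved in Section 6. The Appendix treats \eqref{NS}.

\medskip
{\bf Notations:} The constants $C,\sigma>0$, and those implied by $\lesssim$, $\approx$ and $O(\cdot)$, are independent of $\ka$ and of $g\in(0,g_1]$. Since $\ka\le g_1/R_0$, we always assume that $\ka$ is small. All functions are even in $v_3$. A function is called \emph{even} or \emph{odd} if $f(-y,v_1,-v_2,v_3)$ equals $f$ or $-f$. At fixed $y$ we write
$$\langle f,h\rangle=\int\frac{f\bar h}{W}\dd v,\qquad |f|_l^2=\int\jv^l\frac{|f|^2}{W}\dd v\quad(l=0,\pm1),\qquad |f|_\tr^2=\int|v_2|\frac{|f|^2}{W}\dd v .$$
The $L^2_y$ norm of $|f|_l$ is $\|f\|_l$, and $|f|_{\Gamma_\pm}$ is the norm of $L^2(\Gamma_\pm,|v_2|W^{-1})$. For functions of $y$ alone, $\|\cdot\|$ is the $L^2$ norm.

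\section{Linearized Boltzmann operator}

\subsection{Collision estimates}
Put $\zeta=(|\xi|^2-5T)/2$. Since $\rho T$ is constant,
$$\pa_yM=\big(\xi_1U'/T+\zeta T'/T^2\big)M .$$
The \emph{moments} of $f$ are its integrals in $v$ against $(1,\xi_1,v_2,\zeta)$. We call $f$ \emph{microscopic} if they all vanish; this notion does not depend on $(\rho,U,T)$. Let $\bP f$ be the element of $\operatorname{span}\{1,\xi_1,v_2,\zeta\}M$ with the same moments as $f$. We put $f^\perp=f-\bP f$ and $m[f]=\int v_2f\dd v$. Clearly $|\bP f|_1\lesssim|f|_{-1}$.

Write $L=-Q_s(M,\cdot)=\nu-\CK$, where $\nu\approx\jv$, and let $\CK^+=Q_s^+(M,\cdot)$. We use the following classical facts, cf. \cite[Ch.~3]{Gl}. The operator $L$ is symmetric in $L^2(M^{-1})$, it satisfies $L\bP=\bP L=0$, and
$$\int\bar fLf\,M^{-1}\dd v\ge\sigma\int\jv|f^\perp|^2M^{-1}\dd v .$$
When expressed in terms of $f/\sqrt M$, the operators $\CK$ and $\CK^+$ have kernels, continuous off the diagonal, that are bounded by
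\begin{equation}\label{grad}
C(\ell_1+\ell_1^{-1})e^{-(\ell_1^2+\ell_2^2)/8},\qquad \ell_1=\frac{|\xi-\xi'|}{\sqrt T},\qquad \ell_2=\frac{\big||\xi|^2-|\xi'|^2\big|}{\sqrt T|\xi-\xi'|}.
\end{equation}

\begin{lemma}\label{coll}
The following hold uniformly in $y$.
\begin{itemize}
\item[(a)] $|\pa_y\log W|\lesssim|\log\ka|$ and $|\pa_{v_1}\log W|\lesssim\jv$.
\item[(b)] $|Q^\pm(f,h)|_{-1}\lesssim|f|_1|h|_1$ and $\|\jv^{-1}Q^\pm(f,h)\|_\infty\lesssim\|f\|_\infty\|h\|_\infty$.
\item[(c)] $\CK$ and $\CK^+$ are bounded for $|\cdot|_0$ and for $\|\cdot\|_\infty$. If their kernels are restricted to the set
$$E_N=\{(v,\eta):|v|>N\text{ or }|\eta|>N\text{ or }|\eta_2|<1/N\},$$
both operator norms tend to $0$ as $N\to\infty$, uniformly in $\ka$. The remaining part $\CK_N$ of $\CK$ satisfies $\|\CK_Nf\|_\infty\le C_N\sup_y|f|_\tr$.
\item[(d)] If $s$ is microscopic, then $|\langle s,\bP f\rangle|\lesssim\ka|s|_{-1}|\bP f|_0$.
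\item[(e)] $\re\langle Lf,f\rangle\ge\sigma|f^\perp|_1^2-C\ka^2|\bP f|_0^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $|\pa_yM|\lesssim\jv^2M$ and $M/W\le\min(1,C\ka^{-2}e^{-\sigma|v|^2})$.

For (b), the bound $M\lesssim M_*$ and the conservation laws give
$$W(v')W(v_*')\lesssim M(v)M(v_*)+\ka^2M_*(v)M_*(v_*)\lesssim W(v)M_*(v_*).$$
Together with $\jv\lesssim\langle v'\rangle\langle v_*'\rangle$, this proves the second bound for $Q^+$. By the Cauchy--Schwarz inequality it also gives
$$\frac{|Q^+(f,h)|^2}{\jv W}\lesssim\iint|(v-v_*)\cdot\omega|\frac{|f(v_*')|^2|h(v')|^2}{W(v_*')W(v')}\dd\omega\dd v_* .$$
Integrating in $v$ and changing to pre-collisional variables, we get the first bound. The estimates for $Q^-$ are immediate.

For (c), let $\varpi=\sqrt{M/W}$. In terms of $f/\sqrt W$, the kernels are multiplied by
$$\frac{\varpi(v)}{\varpi(\eta)}\le\max\Big\{1,\Big(\frac{M_*(\eta)M(v)}{M(\eta)M_*(v)}\Big)^{1/2}\Big\}\le\exp\Big(\Big(1-\frac T{T_*}\Big)\frac{\ell_1\ell_2}4+C\ell_1\Big).$$
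Since $\ell_1\ell_2/4\le(\ell_1^2+\ell_2^2)/8$, the new kernels are bounded by $k_*=C\ell_1^{-1}e^{-\sigma(\ell_1^2+\ell_2^2)}$. Integration in polar coordinates centered at $v$ gives
$$\int k_*(v,\eta)\frac{\jv^3}{\langle\eta\rangle^3}\dd\eta\lesssim\jv^{-1},\qquad\int k_*(v,\eta)^2\dd\eta\lesssim1 .$$
If the first integral is restricted to $E_N$, it tends to zero uniformly in $v$; consider $|v|>N/2$ and $|v|\le N/2$ separately. Now (c) follows from Schur's test and the Cauchy--Schwarz inequality.

For (d), write $\bP f=\psi M$. Since $\int s\bar\psi=0$, we have $\langle s,\bP f\rangle=-\int s\bar\psi\,\ka^2M_*/W$. It remains to use $\ka^4M_*^2/W\le\ka^2M_*$.

For (e), note that $\varpi\to1$ locally uniformly as $\ka\to0$. By (c), the operator $\CK$ written in terms of $f/\sqrt W$ differs by $o(1)$, in operator norm on $L^2$, from the same operator written in terms of $f/\sqrt M$. The function $h=f^\perp/\sqrt W$ is orthogonal to $\psi\sqrt W$ for every collision invariant $\psi$, and $|\sqrt W-\sqrt M|\le\ka\sqrt{M_*}$. So its projection onto the functions $\psi\sqrt M$ is $O(\ka|f^\perp|_0)$. The classical coercivity then yields $\re\langle Lf^\perp,f^\perp\rangle\ge2\sigma|f^\perp|_1^2$. By (b) and (d), $|\langle Lf^\perp,\bP f\rangle|\lesssim\ka|f^\perp|_1|\bP f|_0$, and (e) follows.
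\end{proof}

Let $\Phi_1,\Phi_2$ be the microscopic solutions of
$$L\Phi_1=v_2\xi_1M/T,\qquad L\Phi_2=v_2\zeta M/T^2 .$$
We recall from \cite[Theorem 1.1]{JLT} that if $\frac12<q<1$, $s$ is microscopic and $|s|\le\jv^{-2}M^q$, then the microscopic solution of $L\Phi=s$ satisfies $|\Phi|\le C_qM^q$. We apply this to $\Phi_j$ and, inductively, to the equations for its difference quotients in $(\rho,U,T)$, whose right-hand sides are again microscopic. It follows that $\Phi_j$ and all its derivatives in these parameters are $O(M^q)$ for every $q<1$; see also \cite[Theorem 1.2]{JLT}. This includes derivatives in $v_1$, since $\pa_{v_1}\Phi_j=-\pa_U\Phi_j$.

Both functions are odd in $v_2$. Moreover $\Phi_1$ is odd and $\Phi_2$ is even in $\xi_1$. By symmetry and scaling,
\begin{equation}\label{muk}
\mu:=\int v_2\xi_1\Phi_1=\mu_0\sqrt T,\qquad k:=\int v_2\zeta\Phi_2=k_0\sqrt T,\qquad \int v_2\zeta\Phi_1=\int v_2\xi_1\Phi_2=0,
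\end{equation}
with constants $\mu_0,k_0>0$.

\subsection{Solvability}
Let $G(y,v)$ be real and even, with $\|G\|_\infty\le C_0\ka$ for a fixed $C_0$. For $\a\in\mathbb R$ and $\re\lambda\ge0$ set
$$\CT=v_2\pa_y+\ka g\pa_{v_1},\qquad \CL=\CL_{\lambda,\a}=\lambda+i\a v_1+\CT+\ka^{-1}L-\ka^{-1}Q_s(G,\cdot).$$
This is the linearization of \eqref{BE} at $M+G$, acting on $e^{i\a x+\lambda t}f$. We define the \emph{stretching operator} by
$$\CB f=m[f]\,Z,\qquad Z=P^{-1}\bP(v_2^2\pa_yM).$$
A Gaussian integration shows that the moments of $Z$ are
\begin{equation}\label{Z}
(0,\ U',\ 0,\ \tfrac52T').
\end{equation}
Both $\CL$ and $\CB$ preserve parity.

We work in $\BX=\{f:\|f\|_1+\|\CT f\|_{-1}<\infty\}$. Green's formula for $\CT$ holds in $\BX$, by mollification in $v_1$ and truncation in $v$. Applying it with the multiplier $\operatorname{sgn}(v_2)\bar f/W$, we get
$$\Big|\frac{\rm d}{{\rm d}y}|f|_\tr^2\Big|\lesssim|\CT f|_{-1}|f|_1+|\log\ka|\,|f|_1^2 .$$
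Hence $\sup_y|f|_\tr$ is controlled by the norm of $\BX$. Suppose that $|\lambda|,|\a|\le1$ and that $s$ is $\CL f$ or $(\CL-\CB)f$. Then $|\CT f|_{-1}\lesssim\ka^{-1}|f|_1+|s|_{-1}$, so for every interval $J\subset[-1,1]$ of length $\ka$,
\begin{equation}\label{trace}
\sup_J|f|_\tr^2\lesssim\ka^{-1}\int_J|f|_1^2\dd y+\ka\|s\|_{-1}^2 .
\end{equation}

\begin{proposition}\label{fred}
\begin{itemize}
\item[(i)] The map $f\mapsto(\CL f,(f-\CD f)|_{\Gamma_-})$ is Fredholm of index zero from $\BX$ to the space of pairs $(s,b)$ with $\|s\|_{-1}+|b|_{\Gamma_-}<\infty$. The same is true on each parity class, and with $\CL-\CB$ in place of $\CL$.
\item[(ii)] If $f\in\BX$, $\CL f=s$ and $f-\CD f=b$ on $\Gamma_-$, then
$$\|f\|_\infty\lesssim\sup_y|f|_\tr+\ka\|\jv^{-1}s\|_\infty+\|b\|_\infty .$$
\item[(iii)] There is $\Lambda=\Lambda(\ka)$ such that, for $\re\lambda\ge\Lambda$ and all $\a$, the map for $\CL$ in {\rm(i)} is invertible and $\|f\|_\infty\lesssim\ka\|\jv^{-1}s\|_\infty$ when $b=0$.
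\end{itemize}
\end{proposition}

\begin{proof}
Let $\CA=\lambda+i\a v_1+\CT+\ka^{-1}\nu$. If $v_2\ne0$, the backward characteristic $(y-tv_2,\,v_1-t\ka g)$ reaches $\Gamma_-$ in finite time. So $\CA f=s$ is solved explicitly for given incoming data. By Lemma \ref{coll}(a), the derivatives of our weights along $\CT$ are negligible compared with $\ka^{-1}\nu$. Green's formula and the explicit solution give
$$\|f\|_1\lesssim\ka\|s\|_{-1}+\ka^{1/2}|f|_{\Gamma_-},\qquad \|f\|_\infty\lesssim\ka\|\jv^{-1}s\|_\infty+\|f|_{\Gamma_-}\|_\infty .$$
Fix $N$ large. By Lemma \ref{coll}(b),(c) and a Neumann series that converges in both norms, the same solvability and bounds hold for
$$\CL+\ka^{-1}\CK_N=\CA-\ka^{-1}(\CK-\CK_N)-\ka^{-1}Q_s(G,\cdot).$$
Since $\|\CK_Nf\|_\infty+\|\CD f\|_\infty\lesssim\sup_y|f|_\tr$, we obtain (ii).

For (i), it suffices to show that $\CD$, $\CB$ and $\CK_N$ are compact on $\BX$. The first has finite rank, and the second is compact because $m[f]\in H^1(-1,1)$. The kernel of $\CK_N$ is continuous in $y$ with values in $L^2(\dd v\dd\eta)$. Thus $\CK_N$ is a limit in operator norm of finite sums of maps $f\mapsto\psi_1(y,v)\int\psi_2(\eta)f\dd\eta$ with $\psi_2\in C_c^\infty(\{\eta_2\ne0\})$. Testing $\CT f$ against $\psi_2/\eta_2$ shows that $\int\psi_2f\in H^1(-1,1)$. So these maps are compact.

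For (iii), let $b=0$ and $\|\jv^{-1}s\|_\infty<\infty$, so that $\|f\|_\infty<\infty$ by (ii). Write $f=f'+f''$, where $f'$ has zero incoming data and $\CA f''=0$. The explicit solution gives
$$\|f'\|_\infty\lesssim\big((\ka\Lambda)^{-1}+\ka\big)\|f\|_\infty+\ka\|\jv^{-1}s\|_\infty .$$
The outgoing part of $f''$ has crossed the channel and carries a factor $e^{-2\Lambda/|v_2|}$. For large $\Lambda$ it follows that $|j[f]|\lesssim\|f'\|_\infty$ at both walls, and hence $\|f\|_\infty\lesssim\|f'\|_\infty$. This proves the estimate and injectivity. Invertibility follows from (i).
\end{proof}

The proof of (ii) is a one-dimensional form of the $L^2$--$L^\infty$ method of \cite{Guo}.

\subsection{Energy inequality}
We say that $b$ has \emph{zero flux} if $\int_{yv_2<0}|v_2|b\dd v=0$ at each wall. If $f-\CD f=b$, this means that $m[f](\pm1)=0$. On $\Gamma_+$ we put $f^\circ=f-j[f]M_w$.

\begin{proposition}\label{energy}
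Let $|\lambda|,|\a|\le1$. Suppose that $f\in\BX$, $(\CL-\CB)f=s$, and that $f-\CD f=b$ has zero flux. Then
$$\re\lambda\,\|f\|^2+\ka^{-1}\|f^\perp\|_1^2+|f^\circ|_{\Gamma_+}^2\lesssim\ka\|\bP f\|^2+\|\bP s\|\|f\|+\ka\|s\|_{-1}^2+|b|_{\Gamma_-}^2 .$$
\end{proposition}

\begin{proof}
We take the real part of the scalar product of the equation with $f$. The term $i\a v_1$ drops out. The collision term is bounded below by Lemma \ref{coll}(e). By parts (b) and (d) of that lemma,
$$\ka^{-1}|\langle Q_s(G,f),f\rangle|+|\langle s^\perp,f\rangle|\lesssim(|f|_1+|s|_{-1})\big(|f^\perp|_1+\ka|\bP f|_0\big).$$
Green's formula reads
$$2\re\int\langle\CT f,f\rangle\dd y=|f|_{\Gamma_+}^2-|f|_{\Gamma_-}^2+\iint\frac{\CT W}{W^2}|f|^2 .$$

Write $\bP f=\psi M$ with $\psi=\psi_e+v_2m[f]/P$, where $\psi_e$ is even in $v_2$. Then
$$\frac12\int v_2\pa_yM|\psi|^2\dd v=\re\Big(\frac{m[f]}P\int v_2^2\pa_yM\,\bar\psi_e\dd v\Big)=\re\int\CB f\,\bar\psi\dd v .$$
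Inserting factors $M/W$ in these integrals changes them by $O(\ka^2|\bP f|_0^2)$. So the terms quadratic in $\bP f$ cancel to this order, and Lemma \ref{coll}(a) gives
$$\Big|\frac12\int\frac{\CT W}{W^2}|f|^2\dd v-\re\langle\CB f,f\rangle\Big|\lesssim|\log\ka||f^\perp|_1^2+|\bP f|_0|f^\perp|_0+\ka|f|_1^2 .$$

At a wall, $W$ is even in $v_2$ and $M_w/W$ is a constant multiple of $1-\ka^2M_*/W$. We have $f=jM_w+f^\circ$ on $\Gamma_+$ and $f=jM_w+b$ on $\Gamma_-$, where both $f^\circ$ and $b$ have zero flux. As in the proof of Lemma \ref{coll}(d), the cross terms are $O(\ka|j|(|f^\circ|_{\Gamma_+}+|b|_{\Gamma_-}))$. Thus
$$|f|_{\Gamma_+}^2-|f|_{\Gamma_-}^2\ge\tfrac12|f^\circ|_{\Gamma_+}^2-2|b|_{\Gamma_-}^2-C\ka^2\max_{y=\pm1}|j|^2 .$$
By \eqref{trace}, $\ka^2|j|^2\lesssim\ka\|f\|_1^2+\ka^3\|s\|_{-1}^2$. We add these estimates and use Young's inequality to absorb $\|f^\perp\|_1$.
\end{proof}

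\section{Steady Poiseuille flow}

This section is devoted to the first part of the theorem.

\begin{proposition}\label{steady}
For small $\ka$ and all $g\in(0,g_1]$, problem \eqref{BE}--\eqref{BC} has an even steady solution $F_s\ge0$ with $\iint F_s=2$ and $\|F_s-M\|_\infty\lesssim\ka$.
\end{proposition}

Let $F_1=-U'\Phi_1-T'\Phi_2$, so that $LF_1=-v_2\pa_yM$. Let $\CL_0$ be the operator $\CL_{0,0}$ with $G=\ka F_1$. Then $M+\ka F_1+r$ is a steady solution if and only if
\begin{equation}\label{req}
\CL_0r=s_0+\ka^{-1}Q(r,r),\qquad r-\CD r=b_0\ \text{ on }\Gamma_-,
\end{equation}
where
$$s_0=-\ka\big(g\pa_{v_1}M+\CT F_1-Q(F_1,F_1)\big),\qquad b_0=-\ka(F_1-\CD F_1).$$
By \eqref{muk} and \eqref{NS}, $s_0$ is microscopic. Since $m[F_1]=0$, $b_0$ has zero flux. Moreover $\|s_0\|_\infty+\|b_0\|_\infty\lesssim\ka$.

We introduce
$$\varphi_1=v_1v_2,\quad\varphi_2=\tfrac12v_2|v|^2,\qquad\hat\varphi_1=T\Phi_1/M,\quad\hat\varphi_2=(T^2\Phi_2+UT\Phi_1)/M .$$
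The functions $\hat\varphi_j$ and their derivatives in $y$ and $v_1$ grow more slowly than $e^{\epsilon|v|^2}$ for every $\epsilon>0$, so they may be used as test functions. Since $L(\hat\varphi_jM)=(\varphi_jM)^\perp$, the symmetry of $L$ gives
\begin{equation}\label{adj}
\int\hat\varphi_jLf\dd v=\int\varphi_jf^\perp\dd v .
\end{equation}
Finally, set $[r]=\|r\|_\infty+\ka^{-1/2}\|r^\perp\|_1$.

\begin{lemma}\label{stlin}
Let $s$ be even and microscopic, and let $b$ be even with zero flux. Assume that
$$\mathsf D:=\ka^{1/2}\|s\|_{-1}+\ka\|\jv^{-1}s\|_\infty+\|b\|_\infty+\sum_{j=1}^2\Big\|\int\hat\varphi_js\dd v\Big\|_{L^1_y}<\infty .$$
Then there is a unique even $r\in\BX$ with $\CL_0r=s$, $r-\CD r=b$ and $\iint r=0$. It satisfies $m[r]=0$ and $[r]\lesssim\mathsf D$.
\end{lemma}

\begin{proof}
We first prove the estimate. The mass equation shows that $m[r]$ is constant, and it vanishes at the walls. So $\CB r=0$, and Proposition \ref{energy} gives
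\begin{equation}\label{st1}
\ka^{-1/2}\|r^\perp\|_1+|r^\circ|_{\Gamma_+}\lesssim\ka^{1/2}\|\bP r\|+\mathsf D .
\end{equation}

For $\ba=(p,u,\theta)(y)$, a dot will denote the derivative in the direction $\ba$ with respect to $(P,U,T)$. Thus
$$\dot M(\ba)=\big(p/P+\xi_1u/T+\zeta\theta/T^2\big)M .$$
For arbitrary functions $(P,U,T)$ of $y$, with $\rho=P/T$ and $F_1$ defined as above, we have the identity $v_2\pa_yM-Q_s(M,F_1)=v_2MP'/P$. Differentiating it at our profile gives
$$v_2\pa_y\dot M-Q_s(\dot M,F_1)+L\dot F_1=v_2Mp'/P .$$
We test this against $\hat\varphi_j$ and use \eqref{adj} and \eqref{muk}. Since $\dot F_1$ is microscopic,
\begin{equation}\label{Nj}
\CN_j\ba:=\int\hat\varphi_j\big(v_2\pa_y\dot M-Q_s(\dot M,F_1)\big)\dd v=
\begin{cases}(\mu U')^{\displaystyle\cdot},&j=1,\\ (kT'+\mu UU')^{\displaystyle\cdot},&j=2.\end{cases}
\end{equation}

The integrals of $\dot M(\ba)$ against $v_2^2$, $v_2\hat\varphi_1$, $v_2\hat\varphi_2$ are $p$, $\mu u$, $k\theta+\mu Uu$. From now on let $\ba$ be the triple for which these integrals agree with those of $r$. It belongs to $H^1(-1,1)$. Since $m[r]=0$, the function $\bP r$ is also of the form $\dot M(\cdot)$, and therefore
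\begin{equation}\label{st2}
|r-\dot M(\ba)|_1\lesssim|r^\perp|_1 .
\end{equation}
Put $\Sigma_j=\ka^{-1}\int\varphi_jr=\ka^{-1}\int\varphi_jr^\perp$. We test $\CL_0r=s$ against $v_2$, $v_1$, $|v|^2/2$ and $\hat\varphi_j$. In the last case the derivative term $\pa_y\int v_2\hat\varphi_jr$ is unchanged when $r$ is replaced by $\dot M(\ba)$, and the other terms are handled by \eqref{adj} and \eqref{st2}. The result is
\begin{gather*}
p'=0,\qquad\Sigma_1'=g\dot\rho+O(|r^\perp|_1),\qquad\Sigma_2'=g(\rho U)^{\displaystyle\cdot}+O(|r^\perp|_1),\\
\CN_j\ba+\Sigma_j=\int\hat\varphi_js\dd v+O(|r^\perp|_1+\ka|r|_0).
\end{gather*}
Parity gives $\Sigma_j(0)=0$, and the mass condition gives $\int_0^1\dot\rho\dd y=O(\|r^\perp\|_1)$. At a wall, $M_w$ is of the form $\dot M(p,0,0)$. Hence $|u(1)|+|\theta(1)|\lesssim|r^\circ|_{\Gamma_+}+|b|_{\Gamma_-}$.

By \eqref{Nj}, this is a boundary value problem for a linear system of five ordinary differential equations, whose homogeneous version is the linearization of \eqref{NS}. By Lemma \ref{lemA} the latter has only the zero solution for every $g\in[0,g_1]$. Its solution operator is therefore bounded from $L^1$ to $L^\infty$, uniformly in $g$. With \eqref{st1} we obtain
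$$\|\ba\|_{L^\infty}\lesssim\ka^{1/2}\|\bP r\|+\mathsf D .$$
Since $\|\bP r\|\lesssim\|\ba\|_{L^\infty}+\|r^\perp\|_1$, we conclude that $\|\ba\|_{L^\infty}+\ka^{-1/2}\|r^\perp\|_1\lesssim\mathsf D$. Now \eqref{trace} and \eqref{st2} give $\sup_y|r|_\tr\lesssim\mathsf D$, and Proposition \ref{fred}(ii) yields $[r]\lesssim\mathsf D$.

It remains to prove existence. Consider the map of Proposition \ref{fred}(i) on even functions. By the estimate, a non-zero element of its kernel has non-zero mass, so the kernel has dimension at most one. The range lies in the hyperplane $\iint s+\int_{\Gamma_-}|v_2|b=0$. As the index is zero, the range equals this hyperplane and the kernel has dimension one. We use the kernel to arrange $\iint r=0$.
\end{proof}

The next lemma will also be used for time-dependent solutions. The idea of estimating the negative part goes back to Arkeryd--Nouri, cf. \cite{AN}.

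\begin{lemma}\label{pos}
Fix $C_0$ and let $\ka$ be small. If a real function $F$ solves \eqref{BE}--\eqref{BC} along characteristics for $t\le0$, and $\sup_{t,x}\|F-M\|_\infty\le C_0\ka$, then $F\ge0$.
\end{lemma}

\begin{proof}
Write $F=F_+-F_-$. The collision frequency of $F$ is at least $\nu/2$, and the incoming data are positive because $j[F]=j[M]+O(\ka)$. Also $Q^+(F,F)\ge-Q_s^+(F_+,F_-)$ and $F_+\le M+|F-M|$. Integrating along backward characteristics, and taking suprema also over $(t,x)$, we obtain
$$\|F_-\|_\infty\lesssim\|\jv^{-1}Q_s^+(F_+,F_-)\|_\infty\lesssim\|\CK^+F_-\|_\infty+\ka\|F_-\|_\infty .$$
For any fixed $N$, $F_-$ vanishes on $|v|\le N$ when $\ka$ is small. By Lemma \ref{coll}(c), the right-hand side is then $o(1)\|F_-\|_\infty$ as $\ka\to0$. So $F_-=0$.
\end{proof}

{\bf Proof of Proposition \ref{steady}:} Let $r,r'$ be even with $m[r]=m[r']=0$, and put $s=\ka^{-1}Q_s(r,r')$. By Lemma \ref{coll}(b),
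$$\ka^{1/2}\|s\|_{-1}+\ka\|\jv^{-1}s\|_\infty\lesssim\ka^{-1/2}[r][r'] .$$
The function $Q_s(\bP r,\bP r')$ is even in $v_2$, while $\hat\varphi_j$ is odd. So every term in $\int\hat\varphi_js$ contains $r^\perp$ or $r'^\perp$, and $\|\int\hat\varphi_js\|_{L^1_y}\lesssim\ka^{-1/2}[r][r']$. For $(s_0,b_0)$ we have $\mathsf D\lesssim\ka$. By Lemma \ref{stlin}, the map associated with \eqref{req} sends the set of real even $r$ with $m[r]=0$ and $[r]\le C_1\ka$ into itself, for a suitable $C_1$. Its Lipschitz constant is $O(\ka^{1/2})$. The fixed point gives $F_s$, which is non-negative by Lemma \ref{pos}. \qed

\section{Approximate dispersion relation}

From now on $G=F_s-M$. Let $A=K^{7/3}$, $\a=KR^{-1/7}$ and $\de=(\a R)^{-1/3}=K^{-1/3}R^{-2/7}$. We look for $\lambda$ in the form
$$\lambda=-i\a gc,\qquad c=\de\tc .$$
The parameters are related by
\begin{equation}\label{para}
\a^2=A\de,\qquad\ka=g\a\de^3,\qquad\gamma:=g\a\de,\qquad\ka/\gamma=\de^2,\qquad\re\lambda=\gamma\im\tc .
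\end{equation}
We will work with odd functions. They are determined by their values on the lower half of the channel, where we use the variable $Y=1+y\in(0,1)$. Put
$$V=U/g,\qquad S=T'/g,\qquad z=V-c,\qquad d=Y+\de,\qquad\chi_1=\frac\mu\rho,\qquad\chi_2=\frac{2k}{5\rho},\qquad\Pi(Y)=\int_Y^1\rho V^2 .$$
By Lemma \ref{lemA}, $V$ and $S$ are smooth uniformly in $g$, and $V\approx Y$. About $Y=1$, $V$ is even and $S$ is odd. In this section and the next, the arguments $0$ and $1$ refer to $Y$, that is, to the wall and the center line. Let $V_0=V'(0)$, $\chi_0=\chi_1(0)$, and
$$a=\frac{A\,\Pi(0)}{V_0\rho(0)}\approx A,\qquad c_0=a+e^{i\pi/4}V_0\sqrt{\chi_0/a},\qquad D=\{|\tc-c_0|<2/a\}.$$
The viscous sublayer is described, in the variable $X=Y/\de$, by
\begin{equation}\label{sub}
(V_0X-\tc)\Omega_0+i\chi_0\Omega_0''=0\quad(X>0),\qquad i\chi_0\Omega_0'(0)=1 .
\end{equation}
We will show in Section 5 that the eigenvalue condition is close to $\vartheta(\tc)=a$, with $\vartheta$ as in the next lemma.

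\begin{lemma}\label{disp}
Let $A$ be large and $\tc\in D$. Then $\im\tc\approx A^{-1/2}$, and \eqref{sub} has a solution $\Omega_0$ that decays exponentially together with its derivatives. The function $\vartheta(\tc)=-\big(\int_0^\infty\Omega_0\dd X\big)^{-1}$ is holomorphic in $D$, and
$$\vartheta(\tc)-a=\tc-c_0+O(a^{-2}),$$
with a constant independent of $A$.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $\varrho=e^{i\pi/6}(V_0/\chi_0)^{1/3}$ and $x_0=-\varrho\tc/V_0$. Then $|x_0|\approx a$, and $\arg x_0$ is close to $-5\pi/6$. We use the classical expansions, valid as $|x|\to\infty$ in $|\arg x|\le\frac{11}{12}\pi$ (cf. \cite[Appendix]{DR}):
\begin{align*}
\Ai'(x)&=-\frac{x^{1/4}}{2\sqrt\pi}e^{-\frac23x^{3/2}}\Big(1+\frac7{48}x^{-3/2}+O(|x|^{-3})\Big),\\
\int_x^\infty\Ai&=\frac{x^{-3/4}}{2\sqrt\pi}e^{-\frac23x^{3/2}}\Big(1-\frac{41}{48}x^{-3/2}+O(|x|^{-3})\Big).
\end{align*}
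In particular, neither function vanishes at $x_0$. Take $\Omega_0(X)=\Ai(\varrho X+x_0)/(i\chi_0\varrho\Ai'(x_0))$. Since $i\chi_0\varrho^3=-V_0$, this solves \eqref{sub}, and
$$\vartheta=\frac{V_0}{\varrho}\frac{\Ai'(x_0)}{\int_{x_0}^\infty\Ai}=-\frac{V_0}\varrho\big(x_0+x_0^{-1/2}+O(a^{-2})\big)=\tc-e^{i\pi/4}V_0\sqrt{\chi_0/\tc}+O(a^{-2}).$$
Finally, $\tc^{-1/2}=a^{-1/2}+O(a^{-2})$ in $D$.
\end{proof}

\section{Solvability of the relaxed system}

In this section $A$ is fixed and large, constants may depend on $A$, and $\de$ is small. Let
$$\fe=gV^2v_2M/T ,$$
an odd function whose moments are $(0,0,g\rho V^2,0)$. It represents a force normal to the walls. The main result of the section is the following.

\begin{proposition}[Solvability of the relaxed system]\label{relax}
For each $\tc\in D$ there are $f\in\BX$ and $B\in\mathbb C$ such that
\begin{equation}\label{rel}
\CL f=-\de^{1/2}\Delta(\tc)\,\fe,\qquad f=\CD f\ \text{ on }\Gamma_-,\qquad\text{where }\ \Delta(\tc)=1+A\de^{1/2}B .
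\end{equation}
The function $\Delta$ is holomorphic in $D$, and
\begin{equation}\label{rel2}
\Delta(\tc)=1-\frac a{\vartheta(\tc)}+O(\de^{1/2}),\qquad\|f+Bg^{-1}\pa_yM\|\lesssim1 .
\end{equation}
\end{proposition}

The iteration takes place in a space of fluid sources. Let $\BH$ consist of the scalar or $\mathbb C^2$-valued functions $H\in H^1(0,1)$ with $H(1)=0$, and put
$$\|H\|_\BH=\|H'\|+\de^{-1/2}|H(0)| .$$
By Hardy's inequality, $\|H/d\|\lesssim\|H\|_\BH$. For $H=(H_1,H_2)$, let $\CJ H$ be the odd function with $\CJ H=\bP\CJ H$ whose moments for $0<Y<1$ are
$$i\a g\,(0,\ \rho H_1,\ 0,\ \tfrac52\rho H_2).$$
By \eqref{Z}, for odd $f$ we have
\begin{equation}\label{BJ}
\CB f=\CJ(V'w_f,\,Sw_f),\qquad w_f:=\frac{m[f]}{i\a\rho}.
\end{equation}

\subsection{Quasi-compressible approximation}
We begin with two estimates for equations of Airy type.

\begin{lemma}\label{airy}
Let $\chi\in\{\chi_1,\chi_2\}$ and $\tc\in D$. Then $|z|\approx d$, and the following hold.
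\begin{itemize}
\item[(i)] For $h\in L^2(0,1)$ and $h_0\in\mathbb C$, the problem
$$z\Omega+i\de^3(\chi\Omega')'=h,\qquad i\de^3\chi\Omega'(0)=h_0,\qquad\Omega'(1)=0$$
has a unique solution in $H^2$. It satisfies $\de^{1/2}\|\Omega\|_{L^1}+\|d\,\Omega\|+\de^2\|\Omega'\|\lesssim\|h\|+\de^{-1/2}|h_0|$.
\item[(ii)] For $h\in\BH$, the problem
$$z\phi+i\de^3\chi\phi''=h,\qquad\phi(0)=\phi(1)=0$$
has a unique solution in $H^3$. It satisfies $\|\phi\|+\de\|\phi'\|+\de^2\|\phi''\|\lesssim\|h\|_\BH$.
\end{itemize}
Both solution operators are holomorphic in $\tc$.
\end{lemma}

\begin{proof}
Let $\omega=\sin\epsilon+i\cos\epsilon$ with $\epsilon=\epsilon(A)>0$ small. Then $\re(-i\omega)>0$ and
$$\re(\omega z)=(V-\re c)\sin\epsilon+\im c\,\cos\epsilon\gtrsim d .$$
So the Lax--Milgram lemma applies to both problems, after division by $\chi$ in the second. This gives existence, uniqueness and holomorphy.

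Let $d_N=Y+N\de$. In (i) we multiply by $\omega d_N\bar\Omega$ and take the real part:
$$\int d\,d_N|\Omega|^2+\de^3\int d_N|\Omega'|^2\lesssim\de^3\int|\Omega'||\Omega|+\int d_N|h||\Omega|+N\de|h_0||\Omega(0)| .$$
Since $\de^3/d_N\le N^{-2}d\,d_N$, the first term on the right is absorbed for a fixed large $N$. For the last term we use $\de^{3/2}|\Omega(0)|\lesssim\de\|\Omega\|+\de^2\|\Omega'\|$. This proves the $L^2$ bounds, and the $L^1$ bound follows from $\|1/d\|\le\de^{-1/2}$.

In (ii) we multiply by $\omega\bar\phi/(\chi d_N)$:
$$\int\frac d{d_N}|\phi|^2+\de^3\int\frac{|\phi'|^2}{d_N}\lesssim\de^3\int\frac{|\phi'||\phi|}{d_N^2}+\int\frac{|h||\phi|}{d_N}.$$
The first term on the right is absorbed in the same way, so $\|\phi\|\lesssim\|h/d\|\lesssim\|h\|_\BH$. Now $\phi'$ solves problem (i) with source $h'-V'\phi$ and boundary datum $h(0)$. This gives the bounds on $\phi'$ and $\phi''$.
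\end{proof}

Given $H\in\BH$, we consider the pressureless system
\begin{equation}\label{QC}
\left\{\begin{aligned}
&u+w_\flat'=gH_2/T=:q,\\
&zu+V'w_\flat+i\de^3\chi_1u''=H_1+E_1,\\
&z\theta+Sw_\flat+i\de^3\chi_2\theta''=H_2,\\
&u=\theta=0\ \text{ at }Y=0,1,\qquad w_\flat(0)=0,
\end{aligned}\right.
\end{equation}
in which a small error $E_1$ is allowed. Its divergence is prescribed by the source, so that the velocity decouples from the temperature. We also define
$$H_*=(\de^{1/2}\Pi/\rho,\ 0),\qquad\|H_*\|_\BH\lesssim1 .$$

\begin{proposition}\label{quasi}
There is a linear map $H\mapsto(u,\theta,w_\flat,E_1,B)$, holomorphic in $\tc\in D$, such that \eqref{QC} holds and
\begin{multline}\label{QCest}
\de^{1/2}|B|+\|(u+BV',\theta+BS)\|+\|w_\flat-BV\|_{H^1}\\
+\de\|(u',\theta')\|+\de^2\|(u'',\theta'')\|+\de^{-2}\|E_1\|\lesssim\|H\|_\BH .
\end{multline}
Moreover,
\begin{equation}\label{Bstar}
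A\de^{1/2}B(H_*)=\frac a{\vartheta(\tc)}+O(\de^{1/2}).
\end{equation}
\end{proposition}

\begin{proof}
Assume that $\|H\|_\BH=1$. The velocity is built from one Airy step and one Rayleigh step, in the spirit of \cite{GGN}.

{\it Step 1.} Let $\Omega$ solve Lemma \ref{airy}(i) with $\chi=\chi_1$, $h=H_1'-V'q$ and $h_0=H_1(0)$. Define
$$B=-\frac1{V_0}\int_0^1\Omega,\qquad u_1=-\int_Y^1\Omega,\qquad w_1=\int_0^Y(q-u_1).$$
Then $|B|\lesssim\de^{-1/2}$, and Hardy's inequality gives $\|u_1\|\le2\|Y\Omega\|\lesssim1$. So $\|w_1\|_{H^1}\lesssim1$ and $|w_1|\lesssim Y^{1/2}$. The function $u_1-BV'$ vanishes at both endpoints, and the pair $(u_1-BV',\,w_1+BV)$ satisfies the first equation of \eqref{QC}. Put
$$E=z(u_1-BV')+V'(w_1+BV)+i\de^3\chi_1\Omega'-H_1 .$$
The boundary conditions and $V'(1)=0$ give $E(0)=E(1)=0$. The equation for $\Omega$ gives
$$E'=V''(w_1+Bc).$$
Hence $|E'|\lesssim d^{1/2}$, $|E|\lesssim d^{3/2}$ and $\|E''\|\lesssim1$.

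{\it Step 2.} Let
$$I=\int_0^YE/z^2,\qquad w_2=zI,\qquad u_2=-w_2'=-V'I-E/z .$$
Then $zu_2+V'w_2=-E$ and $w_2(0)=u_2(0)=u_2(1)=0$. We have $|I|+|u_2|\lesssim1$ and
$$u_2'=-V''I-\frac{E'}z,\qquad u_2''=-V'''I-\frac{V''E}{z^2}-\frac{E''}z+\frac{V'E'}{z^2}.$$
So $\|u_2'\|+\|u_2''\|\lesssim\de^{-1}$. The functions
$$u=u_1+u_2-BV',\qquad w_\flat=w_1+w_2+BV,\qquad E_1=i\de^3\chi_1(u_2''-BV''')$$
satisfy the first two equations of \eqref{QC} and the corresponding bounds in \eqref{QCest}.

{\it Step 3.} Let $\theta_s=-BSV/z=-BS(1+c/z)$. It vanishes at both endpoints and satisfies $z\theta_s+BSV=0$. It is odd about $Y=1$, so $\theta_s''(1)=0$. For $l\le3$ we have $|\pa_Y^l(\theta_s+BS)|\lesssim\de^{1/2}d^{-1-l}$. It follows that
$$\|\theta_s+BS\|+\de\|\theta_s'\|+\de^2\|\theta_s''\|+\de^3\|\chi_2\theta_s''\|_\BH\lesssim1 .$$
We take $\theta=\theta_s+\phi$, where $\phi$ solves Lemma \ref{airy}(ii) with $\chi=\chi_2$ and
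$$h=H_2-S(w_\flat-BV)-i\de^3\chi_2\theta_s'' .$$
Since $\|h\|_\BH\lesssim1$, this completes the proof of \eqref{QC} and \eqref{QCest}.

{\it Step 4.} For $H=H_*$, the data in Step 1 satisfy $\|h\|\lesssim\de^{1/2}$ and $h_0=\de^{1/2}\Pi(0)/\rho(0)$. Let $\Omega_{\rm app}$ be $\de^{-2}h_0\Omega_0(Y/\de)$, smoothly cut off between $Y=\frac12$ and $Y=\frac34$. It satisfies the same boundary conditions as $\Omega$. Since $V-V_0Y=O(Y^2)$ and $\chi_1-\chi_0=O(Y)$, equation \eqref{sub} gives
$$\|z\Omega_{\rm app}+i\de^3(\chi_1\Omega_{\rm app}')'\|\lesssim\de .$$
By Lemma \ref{airy}(i), $\|\Omega-\Omega_{\rm app}\|_{L^1}\lesssim1$. Thus $B(H_*)=h_0/(\de V_0\vartheta)+O(1)$, which is \eqref{Bstar}.
\end{proof}

We now restore the pressure and pass to the kinetic level.

\begin{proposition}\label{lift}
There is a linear map that assigns to $(H,\tau)\in\BH\times\mathbb C$ an odd function $f_Q\in\BX$ with
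\begin{equation}\label{lifteq}
\CL f_Q=\CJ(H+\tau H_*+\CR_1)-\big(\de^{1/2}\tau+\a^2B(H)\big)\fe+s,\qquad f_Q-\CD f_Q=b\ \text{ on }\Gamma_- .
\end{equation}
Here $\int s\dd v=0$, $b$ has zero flux, and all terms are holomorphic in $\tc$. If $\|H\|_\BH+|\tau|\le1$, then
\begin{gather}
\|\CR_1\|_\BH\lesssim\de^{1/2},\qquad\|\bP s\|\lesssim\gamma\de,\qquad\|s\|_{-1}\lesssim\de^{-1/2},\qquad|b|_{\Gamma_-}\lesssim\ka\de^{-3/2},\label{liftest}\\
\|f_Q+B(H)g^{-1}\pa_yM\|\lesssim1 .\label{shape}
\end{gather}
\end{proposition}

\begin{proof}
Let $(u,\theta,w_\flat,B)$ be given by Proposition \ref{quasi}. We set $w=w_\flat+\hat w$ and $p=\de^{1/2}\tau\Pi+p_1$, where
\begin{equation}\label{press}
\left\{\begin{aligned}
&\hat w'-gS\hat w/T=-i\de^3g\chi_2\theta''/T-g^2zp/P,&&\hat w(0)=0,\\
&p_1'=\a^2\rho\,(zw_\flat-BV^2+z\hat w),&&p_1(1)=0 .
\end{aligned}\right.
\end{equation}
By \eqref{QCest}, $\|\de^3\theta''\|\lesssim\de$, and $zw_\flat-BV^2=z(w_\flat-BV)-cBV$ is bounded in $L^2$. Since $\a^2\lesssim\de$, system \eqref{press} is solved by contraction, and
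\begin{equation}\label{pest}
\|p_1\|_{H^1}\lesssim\de,\qquad\|\hat w\|_{H^1}+\|p\|_{H^1}\lesssim\de^{1/2}.
\end{equation}
Extend $p,u,\theta$ as odd functions of $y$ and $w$ as an even function. Then $u,\theta\in H^2(-1,1)$ and $p,w\in H^1(-1,1)$. Define $f_Q=f_0+f_1$, where
$$f_0=\Big(\frac{gp}P+\frac{\xi_1u}T+\frac{\zeta\theta}{T^2}+\frac{i\a wv_2}T\Big)M,\qquad f_1=-\ka(u'\Phi_1+\theta'\Phi_2).$$
This is an odd element of $\BX$. Estimate \eqref{shape} follows from \eqref{QCest} and \eqref{pest}, because $\a|B|\lesssim1$ and $\ka\lesssim\de^3$. In particular $\|f_Q\|_1\lesssim\de^{-1/2}$.

We compute the moments of $\CL f_Q$, to which the collision terms do not contribute. Note that $\lambda+i\a v_1=i\a(gz+\xi_1)$. The moments of $(i\a(gz+\xi_1)+v_2\pa_y)f_0$ against $1,\xi_1,v_2,\zeta$ are, respectively,
\begin{gather*}
i\a\rho\Big(u+w'-\frac{g(z\theta+Sw)}T+\frac{g^2zp}P\Big),\qquad i\a g\rho\Big(zu+V'w+\frac p\rho\Big),\\
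g(p'-\a^2\rho zw),\qquad\frac52i\a g\rho\Big(z\theta+Sw-\frac{2gzp}{5\rho}\Big).
\end{gather*}
By \eqref{QC} and \eqref{press}, the first vanishes and the third equals $-(\de^{1/2}\tau+\a^2B)g\rho V^2$. By \eqref{muk}, the moments of $v_2\pa_yf_1$ are
$$-\ka\big(0,\ (\mu u')',\ 0,\ (k\theta')'+\mu U'u'\big).$$
Since $-\ka=i\a g\cdot i\de^3$, their second-order parts are exactly the diffusion terms in \eqref{QC}. The remaining terms $i\a(gz+\xi_1)f_1$ and $\ka g\pa_{v_1}f_Q$ have no mass, and their other moments are $O(\ka|(u',\theta')|+\ka|f_0|_0)$. Hence \eqref{lifteq} holds with
$$\CR_1=\Big(V'\hat w+\frac{p_1}\rho,\ \ S\hat w-\frac{2gzp}{5\rho}\Big),$$
with $\int s\dd v=0$, and with
$$\|\bP s\|\lesssim\a g\|E_1\|+\ka\|(u',\theta')\|+\ka\|f_0\|\lesssim\gamma\de .$$
The function $\CR_1$ vanishes at $Y=1$. Its bound follows from \eqref{pest}, $\hat w(0)=0$ and $|z(0)|\lesssim\de$.

Next, $s^\perp=(\CL f_Q)^\perp$. We have $Lf_0=0$, and $\ka^{-1}Lf_1$ cancels the terms of $v_2\pa_yf_0$ that contain $u'$ and $\theta'$. The term containing $p'$ has no microscopic part. Using $\|G\|_\infty\lesssim\ka$ for $\ka^{-1}Q_s(G,f_Q)$, we obtain
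$$\|s^\perp\|_{-1}\lesssim\|(p,u,\theta)\|+\a\|w\|_{H^1}+\ka\|(u,\theta)\|_{H^2}\lesssim\de^{-1/2}.$$

Finally, $u=\theta=w=0$ at the walls, so $f_0$ is a multiple of $M_w$ there. Thus $b=f_1-\CD f_1$, which has zero flux because $m[f_1]=0$. By \eqref{QCest} and interpolation, $|(u',\theta')(0)|\lesssim\de^{-3/2}$. This gives the bound on $b$.
\end{proof}

\subsection{Stokes approximation}
The kinetic Stokes operator is $\CL-\CB$, with the diffuse boundary condition.

\begin{proposition}\label{stokes}
Let $\tc\in D$, let $\|s\|_{-1}+|b|_{\Gamma_-}<\infty$, and assume that $b$ has zero flux. Then the problem
$$(\CL-\CB)f=s,\qquad f-\CD f=b\ \text{ on }\Gamma_-$$
has a unique solution $f\in\BX$. It is odd if the data are odd, the solution operator is holomorphic in $\tc$, and
\begin{equation}\label{stest}
\|f\|\lesssim\gamma^{-1}\|\bP s\|+\de\|s\|_{-1}+\gamma^{-1/2}|b|_{\Gamma_-}.
\end{equation}
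If in addition $\int s\dd v=0$, then $w_f\in H_0^1(-1,1)$ and $\|w_f\|_{H^1}\lesssim\|f\|$.
\end{proposition}

\begin{proof}
By \eqref{para}, $\re\lambda\approx\gamma$ and $\ka=\de^2\gamma$. So the term $\ka\|\bP f\|^2$ in Proposition \ref{energy} is absorbed, and \eqref{stest} follows. In particular the kernel is trivial. Existence follows from Proposition \ref{fred}(i), oddness from uniqueness, and holomorphy from the fact that the operator is affine in $\tc$.

The function $\CB f$ has no mass, by \eqref{Z}. If $s$ has none either, then
$$\pa_ym[f]=-i\a\int(v_1-gc)f\dd v,\qquad m[f]|_{y=\pm1}=0 .$$
This gives the bound on $w_f=m[f]/(i\a\rho)$.
\end{proof}

\subsection{Quasi-compressible-Stokes iteration}
We now combine the two approximations.

\medskip
{\bf Proof of Proposition \ref{relax}:} Let $\|H\|_\BH+|\tau|\le1$, and let $f_Q,s,b$ be given by Proposition \ref{lift}. Let $f_S$ solve the Stokes problem with data $(-s,-b)$. By \eqref{liftest}, \eqref{stest} and \eqref{para},
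$$\|f_S\|\lesssim\de+\de^{1/2}+\gamma^{-1/2}\ka\de^{-3/2}\lesssim\de^{1/2}.$$
By \eqref{BJ}, $\CL f_S=-s+\CJ\CR_2$ with $\CR_2=(V'w_{f_S},Sw_{f_S})$. This function vanishes at both endpoints, and Proposition \ref{stokes} gives $\|\CR_2\|_\BH\lesssim\de^{1/2}$.

By linearity, for all $(H,\tau)$ the function $f=f_Q+f_S$ satisfies $f=\CD f$ on $\Gamma_-$ and
$$\CL f=\CJ\big(H+\tau H_*+\CR(H,\tau)\big)-\big(\de^{1/2}\tau+\a^2B(H)\big)\fe .$$
Here $\CR=\CR_1+\CR_2$ is linear in $(H,\tau)$, holomorphic in $\tc$, and satisfies
$$\|\CR(H,\tau)\|_\BH\lesssim\de^{1/2}(\|H\|_\BH+|\tau|).$$
Take $\tau=1$. For small $\de$, the iteration $H^{n+1}=-H_*-\CR(H^n,1)$ converges in $\BH$, uniformly in $\tc\in D$. Its limit $H$ is holomorphic, and $\|H+H_*\|_\BH\lesssim\de^{1/2}$. For this $H$ we obtain \eqref{rel} with $B=B(H)$, since $\a^2=A\de$.

By \eqref{QCest}, $B(H)=-B(H_*)+O(1)$. So \eqref{Bstar} gives the first part of \eqref{rel2}. The second part follows from \eqref{shape} and the bound on $f_S$. \qed

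\section{Proof of Theorem \ref{main}}

Part (1) is Proposition \ref{steady}.

We turn to part (2). By Lemma \ref{disp} and \eqref{rel2},
$$|\vartheta(\tc)\Delta(\tc)-(\tc-c_0)|\le Ca^{-2}+C_A\de^{1/2}\qquad(\tc\in D),$$
where $C$ does not depend on $A$. We first take $K$, and hence $a$, large. We then take $R_0$ so large that the right-hand side is less than $1/a$. By Rouch\'e's theorem on the circle $|\tc-c_0|=1/a$, the function $\vartheta\Delta$ has a zero $\tc$ inside it. Since $\vartheta$ does not vanish, $\Delta(\tc)=0$.

The corresponding $f$ solves $\CL f=0$ with $f=\CD f$ on $\Gamma_-$. By Proposition \ref{fred}(ii), $\|f\|_\infty<\infty$. Since $B=-1/(A\de^{1/2})$, estimate \eqref{rel2} gives
$$\|A\de^{1/2}f-g^{-1}\pa_yM\|\le C_A\de^{1/2}.$$
As $\|g^{-1}\pa_yM\|\approx1$, the solution is non-trivial. Finally, with constants independent of $K$,
$$\re\lambda=g\a\de\im\tc\approx g\a\de A^{-1/2}=gK^{-1/2}R^{-3/7}.$$

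For part (3), we fix $\ka$, $g$ and $\a$. Call $(\lambda',n)\in\mathbb C\times\mathbb Z$ an \emph{eigenpair} if $\re\lambda'\ge\re\lambda$ and $\CL_{\lambda',n\a}$, with the diffuse boundary condition, has a non-trivial kernel. Then $(\lambda,1)$ is an eigenpair, and every eigenpair has $\re\lambda'<\Lambda$ by Proposition \ref{fred}(iii). Choose an eigenpair for which $\re\lambda'$ is larger than half of the supremum of these real parts. For integers $j,l\ge0$ put
$$\lambda_{jl}=j\lambda'+l\overline{\lambda'},\qquad\a_{jl}=(j-l)n\a .$$
If $j+l\ge2$, then $\re\lambda_{jl}$ exceeds that supremum. So $\CL_{\lambda_{jl},\a_{jl}}$ is injective, and it is invertible by Proposition \ref{fred}(i). The solution $r$ with source $s$ and $b=0$ satisfies
\begin{equation}\label{unif}
\|r\|_\infty\le C'\|\jv^{-1}s\|_\infty,
\end{equation}
with $C'$ independent of $(j,l)$. Indeed, Proposition \ref{fred}(iii) applies to all but finitely many pairs, and Proposition \ref{fred}(i),(ii) apply to each of the others.

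Let $r_{10}$ be an eigenfunction for $(\lambda',n)$, multiplied by $i$ if necessary so that $\re(e^{in\a x}r_{10})\not\equiv0$. Let $r_{01}=\overline{r_{10}}$ and $r_{00}=0$. For $j+l\ge2$ define $r_{jl}$ recursively by
$$\CL_{\lambda_{jl},\a_{jl}}r_{jl}=\ka^{-1}\sum_{j'\le j,\ l'\le l}Q(r_{j'l'},r_{j-j',l-l'}),\qquad r_{jl}=\CD r_{jl}\ \text{ on }\Gamma_- .$$
By uniqueness, $r_{lj}=\overline{r_{jl}}$. By \eqref{unif} and Lemma \ref{coll}(b), the numbers $\beta_N=\sum_{j+l=N}\|r_{jl}\|_\infty$ satisfy $\beta_N\le C''\sum_{0<N'<N}\beta_{N'}\beta_{N-N'}$ for $N\ge2$. Comparison with the Catalan numbers shows that they grow at most geometrically. Hence, for small $\epsilon>0$, the series
$$F=F_s+\sum_{j+l\ge1}\epsilon^{j+l}e^{\lambda_{jl}t+i\a_{jl}x}r_{jl}$$
converges in $\|\cdot\|_\infty$, together with its derivatives in $t$ and $x$, uniformly for $t\le0$. Its sum is a real solution of \eqref{BE}--\eqref{BC} of period $2\pi/\a$ in $x$. For small $\epsilon$,
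$$\sup_x\|F(t)-F_s\|_\infty\le\ka e^{t\re\lambda'}\le\ka e^{t\re\lambda},\qquad F(0)-F_s=2\epsilon\re(e^{in\a x}r_{10})+O(\epsilon^2)\not\equiv0 .$$
Lemma \ref{pos} shows that $F\ge0$. The mass of $F$ is conserved, and letting $t\to-\infty$ shows that it equals the mass of $F_s$. The data $F(t)$ converge to $F_s$ as $t\to-\infty$, yet each of them evolves into $F(0)\ne F_s$. This is the asserted instability. \qed

\section{Appendix}

We prove the properties of \eqref{NS} that were used above.

\begin{lemma}\label{lemA}
For each $g\ge0$, problem \eqref{NS} has exactly one even solution with $P,T>0$. Its linearization has no non-zero even solution. The functions $\rho$, $T$, $V=U/g$ and $S=T'/g$ are smooth in $(y,g)\in[-1,1]\times[0,\infty)$. Moreover, $V'(-1)=1/\mu_0$ and $V\approx1-|y|$, uniformly for $g\le g_1$.
\end{lemma}

\begin{proof}
An even solution of the differential equations is determined by $(P,U(0),T_c)$, where $T_c=T(0)$ and $y=0$ is the center line. We must show that the map
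$$(P,U(0),T_c)\mapsto\Big(U(1),\ T(1),\ \int_0^1\rho\Big)$$
takes the value $(0,1,1)$ exactly once, and that its differential is invertible there. For $g=0$ the map is $(U(0),T_c,P/T_c)$, and the claim is clear.

Let $g>0$. Put $\varsigma=-\mu U'$ and $\beta=\sqrt{\mu_0k_0}$, and introduce $t$ by $\dd t=\dd y/\sqrt T$. The equations become
$$\varsigma_t=gP/\sqrt T,\qquad T_{tt}=-\varsigma^2/\beta^2 .$$
Let $(\Sigma,\Theta)$ solve
$$\Sigma'=\Theta^{-1/2},\qquad\Theta''=-\Sigma^2,\qquad\Sigma(0)=\Theta'(0)=0,\qquad\Theta(0)=1 .$$
The function $\Theta$ is concave and strictly decreasing, so it tends to $0$ at some finite $\tau_*$. Put $I(\tau)=\int_0^\tau\sqrt\Theta$ and $b^2=gP/(\beta T_c)$. Then
$$T=T_c\Theta(bt),\qquad\varsigma=\beta b\sqrt{T_c}\,\Sigma(bt),\qquad y=\sqrt{T_c}\,I(bt)/b .$$
The wall corresponds to $bt=\tau\in(0,\tau_*)$, where $\sqrt{T_c}\,I(\tau)=b$. Thus $P=\beta T_c^2I(\tau)^2/g$, and we may use $(\tau,T_c)$ as coordinates in place of $(P,T_c)$. In these coordinates,
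$$T(1)=T_c\Theta(\tau),\qquad\int_0^1\rho=\frac{\varsigma(1)}g=\frac{\beta T_cI(\tau)\Sigma(\tau)}g .$$
Both quantities equal one if and only if $T_c=1/\Theta(\tau)$ and $\beta I\Sigma/\Theta=g$. The function $I\Sigma/\Theta$ increases from $0$ to $\infty$ on $(0,\tau_*)$, so $\tau$ is uniquely determined. The Jacobian of $(\log T(1),\log\int_0^1\rho)$ with respect to $(\log T_c,\tau)$ is $(\log(I\Sigma/\Theta))'>0$. The parameter $U(0)$ enters only additively in $U(1)$. This proves the claim.

Smoothness in $g\ge0$ now follows from uniqueness and the implicit function theorem. The assertions on $V$ and $S$ follow from $\mu V'=-\int_0^y\rho$ and $kS=-g\int_0^y\mu V'^2$.
\end{proof}

The same formulas give the Mach number on the center line:
$$\frac{U(0)}{\sqrt{5T_c/3}}=\Big(\frac3{2\Pr}\Big)^{1/2}\int_0^\tau\Sigma,\qquad\Pr=\frac{5\mu_0}{2k_0}.$$
As long as $\Theta\ge\frac12$, we have $\Sigma\le\sqrt2\,\tau$ and hence $\Theta\ge1-\tau^4/6$. Therefore $\tau_*^4>3$. Since $\Sigma\ge\tau$, the Mach number exceeds $(9/(8\Pr))^{1/2}$ for large $g$.

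\begin{thebibliography}{99}
\bibitem{AEMN} L. Arkeryd, R. Esposito, R. Marra, A. Nouri, Stability for Rayleigh--B\'enard convective solutions of the Boltzmann equation, Arch. Ration. Mech. Anal. 198 (2010).
\bibitem{AN} L. Arkeryd, A. Nouri, On a Taylor--Couette type bifurcation for the stationary nonlinear Boltzmann equation, J. Stat. Phys. 124 (2006).
\bibitem{C} R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem{CZ} Z. Chang, M. Zhong, Non-isothermal plane Couette flow for the Boltzmann equation in three dimensions, arXiv:2611.08159.
\bibitem{DR} P. Drazin, W. Reid, \emph{Hydrodynamic Stability}, 2nd ed., Cambridge University Press, 2004.
\bibitem{DLY} R. Duan, S. Liu, T. Yang, The Boltzmann equation for plane Couette flow, J. Eur. Math. Soc. 27 (2025).
\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim, R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, Comm. Math. Phys. 323 (2013).
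\bibitem{ELM1} R. Esposito, J. L. Lebowitz, R. Marra, Hydrodynamic limit of the stationary Boltzmann equation in a slab, Comm. Math. Phys. 160 (1994), 49--80.
\bibitem{ELM2} R. Esposito, J. L. Lebowitz, R. Marra, The Navier--Stokes limit of stationary solutions of the nonlinear Boltzmann equation, J. Stat. Phys. 78 (1995).
\bibitem{Gl} R. Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, 1996.
\bibitem{Gre} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GGN} E. Grenier, Y. Guo, T. Nguyen, Spectral instability of general symmetric shear flows in a two-dimensional channel, Adv. Math. 292 (2016).
\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem{H} W. Heisenberg, \"Uber Stabilit\"at und Turbulenz von Fl\"ussigkeitsstr\"omen, Ann. Phys. 74 (1924).
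\bibitem{JLT} N. Jiang, Y.-L. Luo, S. Tang, Grad--Caflisch pointwise decay estimates revisited, arXiv:2206.02677.
\bibitem{KN} Y. Kagei, T. Nishida, Instability of plane Poiseuille flow in viscous compressible gas, J. Math. Fluid Mech. 17 (2015).
\bibitem{LWZ} H. Li, Y. Wang, Z. Zhang, Neutral curves and traveling waves in plane Poiseuille flow, arXiv:2607.21265.
\bibitem{LYZ} S. Li, T. Yang, Z. Zhang, Structural stability of boundary layers in the entire subsonic regime, arXiv:2501.16268.
\bibitem{Lin} C. C. Lin, \emph{The Theory of Hydrodynamic Stability}, Cambridge University Press, 1955.
\bibitem{MWWZ} N. Masmoudi, Y. Wang, D. Wu, Z. Zhang, Tollmien--Schlichting waves in the subsonic regime, Proc. Lond. Math. Soc. 128 (2024).
\bibitem{Th} V. Theofilis, Kinetic linear stability theory for incompressible parallel shear flows with the full Boltzmann collision operator, arXiv:2610.38714.
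\bibitem{AYZ} A. Yang, Z. Zhang, Long-time instability of planar Poiseuille-type flow in compressible fluid, arXiv:2309.06775.
\bibitem{YZ} T. Yang, Z. Zhang, Linear instability analysis on compressible Navier--Stokes equations with strong boundary layer, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2203.17195.
\bibitem{Zou} S. Zou et al., A new linear stability analysis approach for microchannel flow based on the Boltzmann Bhatnagar--Gross--Krook equation, Phys. Fluids 34 (2022).
\end{thebibliography}

\end{document}
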